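\documentclass{amsart}
\usepackage{amssymb}
\usepackage{tikz-cd}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{constr}[thm]{Construction}
\newtheorem{warn}[thm]{Warning}
\newtheorem*{claim*}{Claim}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\Sp}{\mathbf{Sp}}
\newcommand{\fin}{\mathrm{fin}}
\newcommand{\tor}{\mathrm{tor}}
\newcommand{\hq}{/\!\!/}
\newcommand{\ser}[1]{\langle #1\rangle}
\DeclareMathOperator*{\colim}{colim}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\GL}{GL}

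\begin{document}
\title{Locally finite groups vs.~infinite loop spaces of higher height}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the components of the even spaces in the $\Omega$-spectra for $MU$, $BP$, and $E(n)$ are mod $p$ equivalent to classifying spaces of locally finite groups. The same holds for the universal covers of all spaces in the $\Omega$-spectrum for $K(n)$ if $n\ge2$. This extends Quillen's comparison of $B\GL(\overline{\F}_q)$ with $BU$ to all chromatic heights. Along the way, we show that virtually special hyperbolic groups satisfy a version of Serre's goodness for Morava $K$-theories of height at least two, although they do not at height one.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}
\emph{Infinite loop space machines} turn symmetric monoidal categories into connective spectra, and Thomason \cite{thomason} showed that every connective spectrum is obtained in this way. By a theorem of Lenz \cite{lenz}, even connective genuine $G$-spectra need no more input than an ordinary symmetric monoidal category with a $G$-action. These results leave open how much homotopy theory can be produced from input of an \emph{algebraic} kind, because they allow the homotopy type to be stored in non-invertible morphisms. Indeed, Lenz points out that the categories supplied by his theorem need not have any algebraic meaning.

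The examples from which the subject grew, finite sets and vector spaces over finite fields, are groupoids with finite automorphism groups. For a countable groupoid of this kind, the group completion theorem \cite{mcduff-segal} identifies the homology of a component of the $K$-theory space with that of a \emph{locally finite group}, i.e.~a directed union of finite groups. The first question about the reach of such input is therefore which infinite loop spaces have the mod $p$ homology of a locally finite group.

For arbitrary discrete groups there is no restriction \cite{kan-thurston}. For locally finite groups there is: the complex $K$-theory of a finite group is concentrated in even degrees \cite{atiyah}, which rules out $SU$, for instance. The classical positive answers lie at the two ends of the chromatic tower. At one end are the free infinite loop spaces on classifying spaces of finite groups \cite{barratt-priddy}. At the other are $BU$, modelled by $\GL(\overline\F_q)$ through Quillen's Brauer lift \cite{quillen}, and its relatives of height one \cite{fiedorowicz-priddy}. We show that Quillen's theorem has analogues at every height and for complex bordism itself. Fix a prime $p$, and localize all spectra at $p$.

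\begin{introthm}[see Theorem~\ref{thm:main} and Corollary~\ref{cor:MU}]\label{intro:MU}
Let $E$ be $MU$, $BP$, or a Johnson--Wilson spectrum $E(n)$, let $k\in\Z$, and let $X$ be the base component of $\Omega^\infty\Sigma^{2k}E$. Then there are a countable locally finite group $\Lambda$ and a map $B\Lambda\to X$ that induces an isomorphism on mod $p$ homology.
\end{introthm}

In particular, there is a union of finite groups whose $p$-completed classifying space has the $p$-adic complex bordism groups as its homotopy groups in all positive degrees. In the absence of height one, the parity restriction disappears:

\begin{introthm}[see Theorem~\ref{thm:main}]\label{intro:Kn}
The same conclusion holds for the universal cover of the base component of $\Omega^\infty\Sigma^kK(n)$, for all $n\ge2$ and all $k\in\Z$.
\end{introthm}

This is false for $n=1$, see Warning~\ref{warn:one}. In both theorems we also obtain a permutative groupoid with finite automorphism groups whose $K$-theory maps $p$-adically to the connective spectrum in question, with a section on infinite loop spaces (Corollary~\ref{cor:groupoid}). We do \emph{not} prove that the spectrum is itself the $K$-theory of such a groupoid, and our groups are not explicit.

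\subsection*{Goodness for periodic cohomology theories}
A discrete group is \emph{good} in the sense of Serre \cite{serre} if its cohomology with finite coefficients is the colimit of that of its finite quotients. This says little about a periodic theory, since each of the infinitely many differentials on a class might require a deeper quotient. For $K$-theory the problem is real, as odd classes never come from finite quotients. The main work of this paper goes into showing that at higher heights the only obstruction comes from circles.

\begin{introthm}[see Theorem~\ref{thm:extension} and Corollary~\ref{cor:good}]\label{intro:good}
Let $\Pi$ be a torsion-free hyperbolic group that is virtually compact special, and let $n\ge2$. A class in $K(n)^k(B\Pi)$ is pulled back from a finite quotient of $\Pi$ if and only if the induced homomorphism $\Pi\to\pi_1\Sigma^kK(n)$ is trivial.
\end{introthm}

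\subsection*{Related work}
The gap between the cohomology of a profinite group and the colimit over its finite quotients is a failure of hypercompleteness, studied by Clausen and Mathew \cite{clausen-mathew}; it already occurs for $\Z_p$. Our results say that, above height one and for the groups at hand, all of this failure is accounted for by virtually procyclic subgroups. That finite groups are less constrained above height one was first seen in Kriz's example with odd Morava $K$-theory \cite{kriz}.

Our use of flag manifolds follows Quillen \cite{quillen-spectrum} and Hopkins, Kuhn, and Ravenel \cite{hkr}. Proposition~\ref{prop:transfer} is a quantitative relative of Serre's theorem on products of Bocksteins \cite{serre-cd} and of Carlson's theorem on transfer ideals \cite{carlson}. From geometric group theory we use the strict hyperbolization of Charney and Davis \cite{charney-davis} together with theorems of Haglund and Wise \cite{haglund-wise}, Lafont and Ruffoni \cite{lafont-ruffoni}, and Wilton and Zalesskii \cite{wilton-zalesskii}.

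\subsection*{Strategy and outline}
Suppose a finite group $H$ and a map $BH\to X$ are given, and we want to kill a relative homology class. Hyperbolization does this at the price of replacing $H$ by an infinite group $\Pi\supset H$, so we have to descend $B\Pi\to X$ to a finite quotient. The obstruction lies in the homotopy of a genuine equivariant spectrum for the profinite completion of $\Pi$. It is controlled by comparing two growth rates. If $x$ is the Euler class of the reduction mod $p^l$ of a $\Z_p$-valued character of a non-abelian free group, then $x^{cp^l}$ is a sum of transfers, with $c$ independent of $l$. On the other hand, the $p^l$-series is divisible by $x^{p^{2l}}$ modulo $(p,v_1)$.

Section~\ref{sec:reminder} sets up the equivariant language. In Section~\ref{sec:free} we turn the above comparison into a vanishing theorem, which we upgrade to a descent theorem in Section~\ref{sec:descent}. Section~\ref{sec:extension} adds the height one information needed for torsion-free theories and proves Theorem~\ref{intro:good}. Theorems~\ref{intro:MU} and~\ref{intro:Kn} are proved in Section~\ref{sec:main}.

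\section{Profinite equivariant homotopy theory}\label{sec:reminder}
Throughout, homology has coefficients in $\F_p$. Profinite groups are second countable, their subgroups are closed, and their homomorphisms are continuous. We write $Y\hq G$ for homotopy orbits.

\subsection{A reminder on genuine spectra for profinite groups}
Let $\Gamma$ be profinite. We let $\Sp^\Gamma$ be the colimit, in presentable $\infty$-categories and along inflation, of the categories of genuine $\Gamma/N$-spectra for $N$ open and normal, cf.~\cite{bbb}. It is generated by the compact dualizable objects $\Sigma^\infty_+\Gamma/U$ for $U$ open. For any subgroup $\Delta$ we have
\begin{equation}\label{eq:stalk}
\pi_*^\Delta M=\colim_{U\supset\Delta\text{ open}}\pi_*^UM.
\end{equation}
We say that $M$ \emph{vanishes on $\Delta$} if its restriction to $\Sp^\Delta$ is zero.

A \emph{coefficient system} $P$ is an additive presheaf of abelian groups on finite $\Gamma$-sets; an example is the Mackey functor $\underline\pi_*M$. We extend $P$ to profinite $\Gamma$-sets by filtered colimits and abbreviate $P(\Gamma/\Delta)$ to $P(\Delta)$. Then $P(S)$ is the group of global sections of a sheaf on the profinite set $S/\Gamma$ with stalks $P(\Gamma_s)$. Recall that taking global sections over a profinite set is exact.

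A \emph{pro-complex} is a tower $Y=(Y_i)$ of finite $\Gamma$-CW-complexes, each acted on through a finite quotient. We set $M^Y=\colim F(Y_{i+},M)$ and write $I(Y)$ for the fiber of $\mathbb S\to\mathbb S^Y$, so that there is a fiber sequence
\[
I(Y)\wedge M\to M\to M^Y.
\]
Call $Y$ \emph{regular} if its dimension is bounded and the transition maps take cells homeomorphically to cells. Then $M^Y$ has a finite filtration by shifts of the spectra $M^S$, where $S$ runs through the profinite $\Gamma$-sets of cells. Hence $M^Y=0$ if $M$ vanishes on all stabilizers of $\lim Y_i$. Call $Y$ \emph{acyclic} if $\colim H^*(Y_i)=\F_p$. The Smith exact sequences pass to filtered colimits, so the fixed points of a finite $p$-group on an acyclic regular pro-complex are again acyclic.

\begin{constr}\label{constr:hat}
Let $\Pi$ be a residually finite good group that acts cocompactly and with finite stabilizers on a contractible $\Pi$-CW-complex $Y$. The quotients $Y/N$, for a cofinal tower of normal subgroups of finite index that act freely, form a regular pro-complex $\widehat Y$ for the profinite completion $\widehat\Pi$. Goodness implies that it is acyclic.
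\end{constr}

\subsection{Borel theories}
For a spectrum $E$, let $bE\in\Sp^\Gamma$ be the colimit of the inflations of $F(E(\Gamma/N)_+,E)$. Its homotopy groups are
\[
\pi^\Delta_{-k}bE=E^k_\fin(\Delta):=\colim_N E^k(B(\Delta/N)),
\]
with $N$ running through the open normal subgroups of $\Delta$. We write $R$ for the commutative algebra $bMU$.

Let $G$ be a finite quotient of $\Gamma$. Complex $G$-vector bundles have Thom classes in Borel $MU$-cohomology. So a holomorphic $G$-map $f\colon Y\to Z$ of compact complex manifolds has an $R^Z$-linear Gysin map $f_!$ from $R^Y$ to a shift of $R^Z$. If $Y$ is finite and $Z$ is a point, this is a sum of transfers.

\begin{lemma}\label{lemma:split}
Suppose that $Z$ is connected and that $u\in MU^*(Y\hq G)$ is a class for which $f_!u$ has degree zero and restricts to a unit at a point. Then $f_!u$ is a unit, and $M^Z\to M^Y$ is split injective for every $R$-module $M$.
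\begin{proof}
Invertibility of a class in $MU^0(Z\hq G)$ can be tested pointwise. A retraction of $R^Z\to R^Y$ is given by $(f_!u)^{-1}f_!(u\cdot-)$, and we smash it with $M$ over $R$.
\end{proof}
\end{lemma}

Let $v_m$ be the coefficient of $x^{p^m}$ in the $p$-series $[p](x)$ of $MU$, so that $v_0=p$, and put $\ser{p^m}(x)=[p^m](x)/x$.

\begin{constr}
For a homomorphism $\chi\colon\Gamma\to\Z_p$ let $\chi_l=\exp(2\pi i\chi/p^l)$, and let $x_l\in MU^2_\fin(\Gamma)$ be the Euler class of this character. The unit circles $S(\chi_l)$ and the $p$-th power maps between them form a pro-complex $T_\chi$. We have $I(T_\chi)=\colim S^{-\chi_l}$. For an $R$-module $M$, the Thom isomorphisms therefore give
\begin{equation}\label{eq:circle}
\pi_*^\Gamma(I(T_\chi)\wedge M)=\colim_l\pi_{*+2}^\Gamma M,
\end{equation}
where the map from stage $k$ to stage $l$ is multiplication by $\ser{p^{l-k}}(x_l)$.
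\end{constr}

\begin{lemma}\label{lemma:estimate}
For $m\ge b\ge1$, the series $\ser{p^m}(x)$ lies in $(p,v_1)^b+\big(x^{p^{2(m-b)}}\big)$.
\begin{proof}
We have $\ser{p^m}(x)=\prod_{i<m}\ser p([p^i](x))$, and $[p](x)$ is divisible by $x^{p^2}$ modulo $(p,v_1)$. So each of the last $b$ factors lies in $(p,v_1)+\big(x^{p^{2(m-b)}}\big)$.
\end{proof}
\end{lemma}

\subsection{Nil modules}
\begin{defi}
Let $\Gamma$ be a pro-$p$ group. An $R$-module $M$ is \emph{nil} if, for all open $U$ and all $\psi\colon U\to\Z/p\subset U(1)$, each element of $\pi_*^UM$ is killed by a power of $p$, by a power of $v_1$, and by a power of the Euler class $x_\psi$.
\end{defi}

Nil modules are closed under fibers, colimits, restriction to subgroups, and smashing with arbitrary objects of $\Sp^\Gamma$.

\begin{lemma}\label{lemma:nil}
A nil module $M$ that vanishes on an open subgroup is zero.
\begin{proof}
Suppose $M$ vanishes on the open normal subgroup $N$. We show $\pi_*^UM=0$ by induction on $|UN/N|$. If $U\not\subset N$, choose a surjection $\psi\colon U\to UN/N\to\Z/p$. By induction $M$ vanishes on $\ker\psi$, so $M^{S(\psi)}=0$ over $U$. Thus $x_\psi$ acts on $\pi_*^UM$ both invertibly and locally nilpotently.
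\end{proof}
\end{lemma}

\section{Free vs.~procyclic groups}\label{sec:free}
We will freely use that pro-$p$ subgroups of free profinite groups and of free pro-$p$ groups are free pro-$p$ groups \cite{serre}. The goal of this section is the following result.

\begin{thm}\label{thm:vanishing}
Let $A$ be a finitely generated right-angled Artin group, and let $\Gamma\subset\widehat A$ be a pro-$p$ subgroup all of whose finitely generated subgroups are free. Then a nil $R$-module over $\Gamma$ that vanishes on all procyclic subgroups is zero.
\end{thm}

The proof has two ingredients. The first will show that the groups \eqref{eq:circle} vanish, and the second that this suffices.

\subsection{Euler classes as transfers}
\begin{prop}\label{prop:transfer}
Let $\Delta$ be a pro-$p$ group and $\chi\colon\Delta\to\Z_p$ a non-zero homomorphism. Assume that an open subgroup $\Delta'$ has a non-abelian free pro-$p$ quotient through which $\chi|_{\Delta'}$ factors. Then there are proper open subgroups $U_1,\dots,U_r$ and an integer $c$ such that, for all large $l$,
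\[
x_l^{cp^l}\in\sum_{i=1}^r\tr_{U_i}^\Delta MU^*_\fin(U_i).
\]
\begin{proof}
After shrinking $\Delta'$ we may assume that it is normal, of index $p^e$ say. As the free quotient has rank at least two, it has a character $\lambda\colon\Delta'\to\Z/p$ that is non-trivial on $\Delta'\cap\ker\chi$. Put $m=l+e-1$, with $l$ so large that $p^m\Z_p\subset\chi(\Delta')$. The group $\Delta_m=\Delta'\cap\chi^{-1}(p^m\Z_p)$ is normal in $\Delta$, of index at most $p^{m+e}$, and
\[
(\chi/p^m,\lambda)\colon\Delta_m\to(\Z/p)^2
\]
is surjective. This map factors through a free pro-$p$ group. It therefore lifts to the Heisenberg group in $U(p)$, which is generated by a cyclic permutation matrix and by $\mathrm{diag}(1,\zeta_p,\dots,\zeta_p^{p-1})$.

The resulting action of $(\Z/p)^2$ on $\mathbb CP^{p-1}$ has no global fixed point, and it is free outside a finite set $\Sigma$. Consider the coinduced $\Delta$-spaces
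\[
Z_0=\Map_{\Delta_m}(\Delta,\Sigma)\subset Z=\Map_{\Delta_m}(\Delta,\mathbb CP^{p-1}).
\]
The set $Z_0$ is finite, and $Z$ is a complex manifold of dimension $d\le p^{l+2e}$. The line bundle $\mathcal O(1)$ is $\Delta_m$-equivariant thanks to our lift. Hence the sum of its pullbacks from all factors of $Z$ is equivariant for a finite quotient $G$ of $\Delta$, through which we may assume that $\chi_l$ factors. Let $u$ be the $(p-1)$-st power of the Euler class of this sum. Its integral over $Z$ is $1$, so $f_!u$ is a unit for $f\colon Z\to*$ by Lemma~\ref{lemma:split}.

We claim that $\chi_l$ is trivial on the stabilizer of every $z\in Z\smallsetminus Z_0$. Indeed, suppose $g$ fixes $z\in Z$ and $\chi(g)$ has valuation $\nu\le l-1=m-e$. Then $g'=g^{p^{m-\nu}}$ lies in $\Delta_m$, and $\chi(g')$ has valuation exactly $m$. For every $h\in\Delta$, the point $z(h)$ is fixed by $hg'h^{-1}$, which has non-trivial image in $(\Z/p)^2$. So $z\in Z_0$.

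By obstruction theory, $\chi_l^{\oplus(d+1)}$ now has a nowhere vanishing equivariant section over the complement of a tubular neighborhood of $Z_0$. Consequently $x_l^{d+1}u$ is in the image of the Gysin map of $Z_0\subset Z$. Thus $x_l^{d+1}f_!u$, and with it $x_l^{d+1}$, is a sum of transfers from stabilizers of points of $Z_0$.

These stabilizers are proper, because $\Delta_m$ has no fixed point. They contain the intersection $K$ of $\ker\chi$ with the normal core of $\ker\lambda$. The group $K$ is independent of $l$, and $\Delta/K$ is finitely generated. So we may take for the $U_i$ the finitely many maximal subgroups containing $K$, and $c=p^{2e}+1$.
\end{proof}
\end{prop}

\subsection{Jacobians}
\begin{prop}\label{prop:jacobian}
Let $\Phi$ be a finitely generated free group, $U$ a pro-$p$ group, and $f\colon U\to\widehat\Phi$ a homomorphism. Let $M$ be a nil $R$-module over $U$ that vanishes on $\ker f$. Assume that $I(T_\chi)\wedge M=0$ over $f^{-1}(\widehat{\Phi'})$ whenever $\chi$ is induced by a homomorphism $\Phi'\to\Z$ from a subgroup of finite index. Then $\pi_*^UM=0$.
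\begin{proof}
We may assume $\Phi\ne1$. Choose a bouquet of circles with fundamental group $\Phi$ and a $\pi_1$-surjective map to it from a compact Riemann surface. Each finite quotient $G=\Phi/\Phi'$ gives a $G$-map $C\to\Theta$ of connected covers. The graphs $\Theta$ form a regular pro-complex whose stabilizers in $U$ equal $\ker f$. So any given $a\in\pi_*^UM$ dies in $M^\Theta$, and hence in $M^C$, for some $G$. We may assume that $p$ divides $|G|$, in which case the genus $g$ of $C$ is $1$ modulo $p$.

Choose $d>2g$ prime to $p$ and put $T=\Pic^d(C)$. In the sequence of $G$-maps
\[
C\times\Sym^{d-1}C\to\Sym^dC\to T
\]
the first has degree $d$, and the second is a bundle with fiber $\mathbb CP^{d-g}$. Pull back the Euler class of the vertical tangent bundle along the first map and push it forward to $T$. The result restricts to $d(d-g+1)$ at a point, which is a unit. Since $a$ dies on $C\times\Sym^{d-1}C$, Lemma~\ref{lemma:split} shows that it dies in $M^T$.

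As $\Phi$ is free, its action on the torus $T$ lifts to the universal cover $\widetilde T$. The quotients $\widetilde T/p^l\pi_1T$ form a pro-complex $T_\bullet$ over $T$. The group $\Phi'$ acts by deck transformations, i.e.~through a homomorphism to $\Z^{2g}$, so over $\Phi'$ the tower $T_\bullet$ is a product of $2g$ towers $T_\chi$. By assumption, the fiber of $M\to M^{T_\bullet}$ thus vanishes on an open subgroup of $U$, and it is zero by Lemma~\ref{lemma:nil}. This map factors through $M^T$, whence $a=0$.
\end{proof}
\end{prop}

\subsection{Right-angled Artin groups}
Let $s$ be a standard generator of $A$, let $A_s$ be the subgroup generated by the others, and let $\rho_s\colon A\to A_s$ be the retraction that kills $s$. Choose a cofinal tower of finite quotients $G_i$ of $A_s$. Let $L_i\subset G_i$ be generated by the images of the generators adjacent to $s$, and put
\[
W_i=\langle G_i,s\mid [s,L_i]=1\rangle.
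\]
These groups are virtually free, and their Bass--Serre trees $Y_i$ form a tower. Every finite quotient of $A$ factors through some $W_i$, so the surjections $f_i\colon\widehat A\to\widehat W_i$ identify $\widehat A$ with $\lim\widehat W_i$. Call a pro-$p$ subgroup $\Delta\subset\widehat A$ \emph{$s$-elliptic} if all $f_i(\Delta)$ are finite, and \emph{$s$-elementary} if they are all virtually procyclic.

\begin{lemma}\label{lemma:elliptic}
If $\Delta$ is $s$-elliptic for all $s$, it is trivial. If it is $s$-elementary for all $s$, it is solvable.
\begin{proof}
Let $\Delta$ be $s$-elliptic and $g\in\Delta$. By Smith theory $f_i(g)$ fixes a vertex of $\widehat Y_i$, so it is conjugate into $G_i$. By compactness $g$ is conjugate into $\widehat A_s$, and hence conjugate to $\rho_s(g)$. If this holds for all $s$, then $g$ is conjugate to its image under the composite of all the $\rho_s$, which is trivial.

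The second derived subgroup of a virtually procyclic group is finite. Indeed, the centralizer of an open normal procyclic subgroup contains the first derived subgroup, and its own derived subgroup is finite by Schur's theorem. So the second statement follows from the first.
\end{proof}
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:vanishing}]
Solvable subgroups of $\Gamma$ are procyclic by hypothesis. Using Lemma~\ref{lemma:elliptic} and treating one generator at a time, we are reduced to the following statement: a nil module $M$ over a subgroup $\Delta\subset\Gamma$ is zero if it vanishes on all $s$-elementary subgroups, for one fixed $s$.

\begin{claim*}
If $U\subset\Delta$ is open and $\chi\colon U\to\Z_p$ factors through some $f_i(U)$, then $I(T_\chi)\wedge M=0$ over $U$.
\end{claim*}

As $U$ is arbitrary, it suffices to consider $\pi_*^U$. If this is non-zero, \eqref{eq:circle} provides $a\in\pi_*^UM$ and $k$ with $\ser{p^{l-k}}(x_l)a\ne0$ for all $l\ge k$. By \eqref{eq:stalk} and Zorn's Lemma there is a minimal subgroup $\Delta_0\subset U$ on which all these elements remain non-zero. We restrict to $\Delta_0$.

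The character $\chi$ is non-zero on $\Delta_0$, as otherwise our elements would be the $p^{l-k}a$. Moreover, $\Delta_0$ is not $s$-elementary, so for some $j\ge i$ the group $f_j(\Delta_0)$ has a non-abelian free open subgroup. Hence Proposition~\ref{prop:transfer} applies to $\Delta_0$. By minimality there is a $k'$ such that $a'=\ser{p^{k'-k}}(x_{k'})a$ restricts to zero on $U_1,\dots,U_r$. Frobenius reciprocity gives $x_l^{cp^l}a'=0$ for all large $l$. We also have $(p,v_1)^ba'=0$ for some $b$. Since
\[
p^{2(l-k'-b)}\ge cp^l
\]
for large $l$, Lemma~\ref{lemma:estimate} yields $\ser{p^{l-k}}(x_l)a=\ser{p^{l-k'}}(x_l)a'=0$. This contradiction proves the claim.

Now consider the nil module $M_i=I(\widehat Y_i)\wedge M$. It vanishes on $\Delta\cap\ker f_i$, because $p$ acts invertibly on the underlying spectrum of $I(\widehat Y_i)$. Let $\Phi\subset W_i$ be free of finite index. By the claim, Proposition~\ref{prop:jacobian} applies to $M_i$ over every open subgroup of $\Delta\cap f_i^{-1}(\widehat\Phi)$. So $M_i=0$ by Lemma~\ref{lemma:nil}, and therefore $M\simeq\colim_iM^{\widehat Y_i}$. The right hand side is $M^Y$ for a regular pro-graph $Y$ with $s$-elliptic stabilizers, so it is zero.
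\end{proof}

For later use we record another consequence of Lemma~\ref{lemma:elliptic}.

\begin{lemma}\label{lemma:character}
Let $\Gamma$ be a pro-$p$ group with an open subgroup that embeds into $\widehat A$, and let $C\subset\Gamma$ be isomorphic to $\Z_p$. For all sufficiently small open normal subgroups $N$ there is a homomorphism $CN\to\Z_p$ that is non-zero on $C$.
\begin{proof}
For suitable $s$ and $i$, some $g\in C$ has non-trivial image $\bar g$ in an open free profinite subgroup of $\widehat W_i$. Choose an open normal subgroup $N'$ of the latter that misses $\bar g$. Then $\langle\bar g\rangle N'$ is free, so its projection to the cyclic $p$-group $\langle\bar g\rangle N'/N'$ lifts to $\Z_p$. We obtain a $\Z_p$-valued character of an open subgroup of $\Gamma$ that is non-zero on $g$. Restrict it to $N$ and transfer it to $CN$. By the double coset formula, the result is non-zero on $C$.
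\end{proof}
\end{lemma}

\section{Descent to small subgroups}\label{sec:descent}
In this section and the next we fix a finite group $G$ and a connected aspherical finite $G$-CW-complex $Q$ on which $G$ acts freely away from finitely many vertices. We assume that $\pi_1Q$ is hyperbolic and virtually compact special. Write $Q\hq G=B\Pi$, and let $\Gamma$ be a Sylow pro-$p$ subgroup of $\widehat\Pi$. We need three known facts:
\begin{enumerate}
\item $\Pi$ is residually finite and good \cite[Section~3]{minasyan-zalesskii}.
\item Some normal subgroup $\Pi_0\subset\Pi$ of finite index, contained in $\pi_1Q$, has a profinite completion that embeds into that of a right-angled Artin group. This holds because compact special groups are virtually virtual retracts of such groups \cite{haglund-wise}, see also \cite[Section~2]{minasyan-zalesskii}.
\item Finitely generated pro-$p$ subgroups of the profinite completion of a torsion-free, hyperbolic, virtually compact special group are free \cite[Theorem~F]{wilton-zalesskii}.
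\end{enumerate}
Thus Theorem~\ref{thm:vanishing} applies to $\Gamma_0=\Gamma\cap\widehat\Pi_0$. We write $\widehat Q$ for the pro-complex that Construction~\ref{constr:hat} associates to the universal cover of $Q$, and we put
\[
J(F)=I(\widehat Q)\wedge bF.
\]

\subsection{Small subgroups}
\begin{defi}
A subgroup $V\subset\Gamma$ is \emph{small} if $V\cap\Gamma_0$ is procyclic. A coefficient system or $\Gamma$-spectrum is \emph{reduced} if it vanishes on all finite subgroups.
\end{defi}

\begin{lemma}\label{lemma:small}
\begin{enumerate}
\item Each non-trivial finite subgroup of $\Gamma$ fixes exactly one point of $\lim\widehat Q$. In particular, its centralizer is finite.
\item If the underlying spectrum of $M\in\Sp^\Gamma$ has $p$-power torsion homotopy groups, then $I(\widehat Q)\wedge M$ is reduced.
\item Every subgroup $C\cong\Z_p$ has procyclic centralizer and small normalizer. An infinite small subgroup is isomorphic to $\Z_p$ or, if $p=2$, to the dihedral group $\Z_2\rtimes\Z/2$.
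\end{enumerate}
\begin{proof}
(1) The fixed points are zero-dimensional, and they are acyclic by Smith theory. All stabilizers have order at most $|G|$.

(2) By (1), the geometric fixed points of $I(\widehat Q)$ at non-trivial finite subgroups vanish. On its underlying spectrum $p$ acts invertibly.

(3) Two elements of $\Gamma_0$ that normalize $C$ each generate a solvable, hence procyclic, group together with $C\cap\Gamma_0$. So they both centralize $C\cap\Gamma_0$, and the free group that they generate with it has non-trivial center. It follows that the normalizer of $C$ meets $\Gamma_0$ in a procyclic group, i.e.~it is small. The centralizer $C'$ of $C$ is torsion-free by (1) and has open center, so it is abelian by Schur's theorem, and hence procyclic. The quotient of the normalizer by $C'$ is a finite $p$-subgroup of $\Z_p^\times$. If it is non-trivial, then $p=2$, and it is generated by an element that inverts $C'$ and therefore has square $1$. Finally, an infinite small $V$ normalizes $V\cap\Gamma_0\cong\Z_p$.
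\end{proof}
\end{lemma}

We will need a companion to Theorem~\ref{thm:vanishing} for modules that are not nil.

\begin{lemma}\label{lemma:support}
An $R$-module $M$ over $\Gamma$ that vanishes on an open subgroup and on all small subgroups is zero.
\begin{proof}
By the induction used for Lemma~\ref{lemma:nil}, it suffices to show $\pi_*^UM=0$ when $M$ vanishes on the kernel of a surjection $\psi\colon U\to\Z/p$. Let $U$ act on $\Omega=\psi^{-1}(1)$ by conjugation. The subgroups $\langle g\rangle$ for $g\in\Omega$ form a profinite $U$-set. The finite ones form a closed subset, which maps continuously to the vertices of $\lim\widehat Q$ by Lemma~\ref{lemma:small}(1). Let $Y$ be the pushout along this map. It is a profinite $U$-set with small stabilizers.

The map $q\colon\Omega\to Y$ identifies commuting elements. Indeed, if one of them has finite order, they fix the same vertex. Otherwise both generate their common procyclic centralizer in $U$, since neither is a $p$-th power in $U$.

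Let $a\in\pi_*^UM$. As $M^Y=0$, the class $a$ dies in $M^{Y'}$ for a finite quotient $Y'$ of $Y$. By compactness there is a finite quotient $\bar U$ of $U$, through which $\psi$, the action on $Y'$, and $q\colon\Omega\to Y'$ factor, such that elements of $\Omega$ that commute in $\bar U$ have the same image in $Y'$. Let $Z$ be the flag manifold of a faithful representation of $\bar U$, and let $Z'$ be the union of the fixed sets $Z^g$ for $g\in\Omega$. The stabilizers in $\bar U$ are abelian, so sending $Z^g$ to $q(g)$ defines an equivariant map $Z'\to Y'$. Thus $a$ dies in $M^{Z'}$. But $M^Z\simeq M^{Z'}$ because $M$ vanishes on $\ker\psi$, and $M\to M^Z$ is split injective by Lemma~\ref{lemma:split}. So $a=0$.
\end{proof}
\end{lemma}

\subsection{Compatible families}
The small subgroups form a closed subset of the profinite space of all subgroups. Hence their left cosets form a profinite $\Gamma$-set $S$. Its stabilizers are small, and every small subgroup has a fixed point. For a coefficient system $P$ and an open subgroup $U$, we let $\check P(U)$ be the zeroth cohomology of the cosimplicial group $P(\Gamma/U\times S^{\bullet+1})$.

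By construction, $\check P(U)$ embeds into the product of the $P(V)$ over all small $V\subset U$, and it commutes with filtered colimits in $P$. The map $P\to\check P$ is an isomorphism at every small subgroup, since a fixed point provides an extra degeneracy. If $P$ is a Mackey functor, then so is $\check P$.

\begin{prop}\label{prop:exact}
If $P$ is reduced, then $P(\Gamma/U\times S^{\bullet+1})$ has no higher cohomology. In particular, $P\mapsto\check P(U)$ is exact on reduced coefficient systems.
\begin{proof}
We treat $U=\Gamma$; the argument for other $U$ is the same. For an open normal subgroup $N\subset\Gamma_0$, let $P_N\subset P$ consist of the elements that vanish on all open subgroups $U'$ with $U'\cap\Gamma_0\subset N$. These subsystems exhaust $P$. Otherwise some element would be non-zero on such a subgroup $U'_N$ for each $N$ in a cofinal tower. A subsequence of the $U'_N$ would converge to a finite subgroup, and our element would vanish on an open subgroup containing this limit, which is absurd. So we may assume $P=P_N$.

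Let $S_k\subset S^{k+1}$ be the closed set of points whose stabilizer meets $\Gamma_0\smallsetminus N$. Then $P(S^{k+1})=P(S_k)$. For $s\in S_k$, the procyclic group $\Gamma_s\cap\Gamma_0$ has a unique subgroup $C_s$ whose image in $\Gamma/N$ has order $p$. The map $s\mapsto C_s$ has closed graph, so it is continuous, and it is invariant under the simplicial operators. Our complex is therefore obtained by taking global sections of a complex of sheaves on the profinite set of conjugacy classes of the groups $C_s$. The stalk at $C$ is
\[
P\big(\Gamma\times_V(S^C)^{\bullet+1}\big),
\]
where $V$ is the normalizer of $C$. As $V$ is small, it fixes a point of $S^C$, so the stalk has no higher cohomology.
\end{proof}
\end{prop}

\begin{lemma}\label{lemma:dress}
Let $P$ be a $p$-local Mackey functor and $s\in\check P(U)$. Then $p^as$ comes from $P(U)$ for some $a$.
\begin{proof}
The element $s$ comes from a \v Cech cocycle $s'$ on a finite quotient $S'$ of the $U$-set $S$. The rational Burnside ring of a finite group has an idempotent supported on the subgroups with a fixed point in $S'$, and this is a transfer from $S'$. So there is an element $\beta$ of the Burnside ring of $S'$ whose transfer to $U$ restricts to a non-zero integer $m$ on $S'$. By the double coset formula and the cocycle condition, $\tr(\beta s')$ restricts to $ms'$.
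\end{proof}
\end{lemma}

\subsection{The descent theorem}
For an $MU$-module $F$ write $F_m$ for the iterated cofiber $F/(v_0,\dots,v_{m-1})$. We say that $F$ has \emph{bounded height} if $F_m=0$ for some $m$.

\begin{thm}\label{thm:descent}
Let $F$ be an $MU$-module of bounded height such that $\pi_*F$ is $(p,v_1)$-power torsion, and let $P=\underline\pi_*J(F)$. Then $P(\Gamma)\to\check P(\Gamma)$ is an isomorphism.
\begin{proof}
For a reduced $R$-module $M$, let $D(M)$ be the fiber of $M\to\operatorname{Tot}M^{S^{\bullet+1}}$. By Proposition~\ref{prop:exact}, the Bousfield--Kan spectral sequence is concentrated on its zero line, so the homotopy of the totalization is $(\underline\pi_*M)\check{\ }$. It follows that the exact functor $D$ commutes with filtered colimits, and that $D(M)$ vanishes on small subgroups.

If $M$ is nil, then so is $D(M)$, and $D(M)=0$ by Theorem~\ref{thm:vanishing} and Lemma~\ref{lemma:nil}. If $M$ vanishes on an open subgroup, then so does $D(M)$, and $D(M)=0$ by Lemma~\ref{lemma:support}.

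We now prove $D(J(F_m))=0$ by descending induction on $m$; the case $m=0$ is the theorem. All modules to which we apply $D$ are reduced by Lemma~\ref{lemma:small}(2). If $D(J(F_{m+1}))=0$, then $v_m$ acts invertibly on $D(J(F_m))$, which is therefore equivalent to $D(J(F_m)[v_m^{-1}])$. Consider the map
\[
(bF_m)[v_m^{-1}]\to b(F_m[v_m^{-1}]).
\]
It is the colimit of the base changes to $R$ of the corresponding maps for the finite groups $\Gamma/N$, and each of those is an underlying equivalence. So its fiber is a filtered colimit of $R$-modules that vanish on open subgroups.

The target is zero for $m\le1$. For $m\ge2$ it is nil. Indeed, $v_0,\dots,v_{m-1}$ act nilpotently on $F_m$, and $[p](x_\psi)=0$, while $[p](x)$ is a unit multiple of $x^{p^m}$ once these elements are killed and $v_m$ is inverted. After smashing with $I(\widehat Q)$, both the fiber and the target are thus annihilated by $D$, which completes the induction.
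\end{proof}
\end{thm}

\section{Hyperbolic groups vs.~their finite quotients}\label{sec:extension}
Write $E_\tor$ for the fiber of $E\to E[1/p]$. An $MU$-module $F$ of bounded height will be called
\begin{itemize}
\item \emph{of torsion type} if $\pi_*F$ is $(p,v_1)$-power torsion, and
\item \emph{of even type} if $F=E_\tor$ for an $MU$-module $E$ whose homotopy groups are torsion-free and concentrated in even degrees.
\end{itemize}
We keep the notation of Section~\ref{sec:descent}.

\begin{thm}\label{thm:extension}
Let $y\in F^0(B\Pi)$, and assume one of the following:
\begin{enumerate}
\item $F$ is of torsion type, and $y$ lifts to $\tau_{\ge2}F$;
\item $F$ is of even type, and the image of $y$ in $F[v_1^{-1}]^0(B\Pi)$ is pulled back from a finite quotient of $\Pi$.
\end{enumerate}
Then $y$ is pulled back from a finite quotient of $\Pi$.
\end{thm}

The homotopy orbits of the $N$-th stage of $\widehat Q$ by $\Pi/N$ are $B\Pi$ for all $N$. We therefore have an exact sequence
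\begin{equation}\label{eq:obstruction}
F^0_\fin(\widehat\Pi)\to F^0(B\Pi)\xrightarrow{\partial}\pi_{-1}^{\widehat\Pi}J(F),
\end{equation}
and the task is to show that $\partial y=0$. This needs some preparation.

\subsection{Computations on small subgroups}
\begin{lemma}\label{lemma:local}
Let $V$ be an infinite small subgroup, and let $V_0\subset V$ be the standard dense copy of $\Z$ or $\Z\rtimes\Z/2$. For spectra $F$ with $p$-power torsion homotopy there is a natural exact sequence
\[
\cdots\to\pi^V_{-k}J(F)\to F^k_\fin(V)\to F^k(BV_0)\to\pi_{-k-1}^VJ(F)\to\cdots
\]
that receives a map from \eqref{eq:obstruction}. If $V$ is dihedral, its middle map is split surjective.
\begin{proof}
Let $Y$ be the tower of circles $\mathbb R/p^l\Z$ with the evident $V$-action. The proof of Lemma~\ref{lemma:small}(2) shows that $I(Y)\wedge bF$ is reduced as well. Since $Y$ and $\widehat Q$ are regular with finite stabilizers, both maps
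\[
(bF)^{\widehat Q}\to(bF)^{\widehat Q\times Y}\leftarrow(bF)^Y
\]
are equivalences over $V$. The $V$-equivariant homotopy of the right hand term is $F^{-*}(BV_0)$. For the last statement, note that $B\Z/2\vee B\Z/2\to B(\Z/2\times\Z/2)$ is stably split injective.
\end{proof}
\end{lemma}

Let $E$ be an $MU$-module with torsion-free even homotopy. The Gysin sequence gives
\[
\widetilde E_\tor^*(B\Z/p^k)=\widetilde E^*(B\Z/p^k)=x_kE^*[[x_k]]/[p^k](x_k)E^*[[x_k]].
\]
Restricting to the $2$-skeleton shows that the map to $\widetilde E_\tor^*(S^1)=E^{*-2}\otimes\Q/\Z$ sends $ex_k$ to $\pm e/p^k$ and kills the multiples of $x_k^2$. As $p^kx_k$ is such a multiple, we get an exact sequence
\begin{equation}\label{eq:Zp}
0\to\bigcup_kx_k^2E^*[[x_k]]\to\widetilde E^*_\fin(\Z_p)\to\widetilde E^*_\tor(S^1)\to0,
\end{equation}
where the union is formed inside the middle term. For $V\cong\Z_p$, Lemma~\ref{lemma:local} identifies the left hand term with $\pi_{-*}^VJ(E_\tor)$.

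\subsection{The contribution of height one}
Fix $F=E_\tor$ of even type. Let $L$ be the $p$-completion of $E[v_1^{-1}]$. Its homotopy is again torsion-free and even, and $L_\tor=F[v_1^{-1}]$.

\begin{lemma}\label{lemma:KU}
The spectrum $L_\tor$ is a retract of a sum of copies of $KU_\tor$.
\begin{proof}
It is a retract of $BP\wedge L_\tor$, and smashing with $L_\tor$ inverts $K(1)$-equivalences. By Hovey and Sadofsky \cite{hovey-sadofsky}, $BP$ is $K(1)$-locally a sum of even suspensions of the Adams summand of $KU$. So $L_\tor$ is a retract of a sum of copies of $(KU\wedge L)_\tor$. Since $KU_*MU$ is flat over $MU_*$, the homotopy of $KU\wedge L$ is torsion-free and even. Hence $(KU\wedge L)_\tor$ is a $KU$-module whose homotopy is divisible torsion and concentrated in odd degrees, and such a module is a sum of copies of $KU_\tor$.
\end{proof}
\end{lemma}

If $F_K$ is such a sum and $W$ is the $p$-completion of the free abelian group on its summands, then Atiyah's theorem \cite{atiyah} gives
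\begin{equation}\label{eq:atiyah}
F_K^0(BH)=\widetilde{KU}{}^0(BH)\otimes_{\Z_p}W
\end{equation}
for every finite group $H$. Here $\widetilde{KU}{}^0(BH)$ is a finitely generated free $\Z_p$-module in which the augmentation ideal $IR(H)$ of the representation ring has dense image. For a $p$-group it equals $IR(H)\otimes\Z_p$.

\begin{prop}\label{prop:one}
Let $P=\underline\pi_0J(F)$ and $P''=\underline\pi_0J(L_\tor)$. Then $\check P''(\Gamma)$ is the sum of the images of $\check P(\Gamma)$ and of $P''(\Gamma)$.
\begin{proof}
Put $O=\underline\pi_*J(MU_\tor)$. Multiplication by classes in $E^*_\fin$ and $L^*_\fin$ of the appropriate degree maps $O$ to $P$ and $P''$, respectively. We need three observations.

(i) \emph{The map $\widetilde E^*_\fin(\Z_p)\to\widetilde L^*_\fin(\Z_p)/p^a$ is surjective for all $a$.} It suffices to treat $a=1$. Modulo $p$, the series $[p^k](x)$ is a unit multiple of $x^{p^k}$ once $v_1$ is inverted. So $x_k^{p^k}$ acts as zero on the target, which is spanned by the elements $v_1^{-j}ex_k^i$ with $e\in E^*$ and $i,j\ge1$. By Lemma~\ref{lemma:estimate}, for large $l$ the class $x_k=x_l\ser{p^{l-k}}(x_l)$ lies in the ideal $(px_l,v_1^jx_l,x_l^{p^l+1})$. This clears the denominator.

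(ii) \emph{If $C\cong\Z_p$, each element of $P''(C)$ is a product of an element of $\widetilde L^*_\fin(C)$ with one of $O(C)$.} We have $x_k\equiv p^kx_{2k}$ modulo $x_{2k}^2$, so $x_k^2$ is a multiple of $x_{2k}^3=x_{2k}\cdot x_{2k}^2$. Now apply \eqref{eq:Zp} to $L$ and to $MU$.

(iii) \emph{If $V$ is dihedral with rotation subgroup $C$, then $\tr\colon P''(C)\to P''(V)$ is surjective.} By Lemma~\ref{lemma:KU} we may replace $L_\tor$ by $F_K$. By Lemma~\ref{lemma:local} and \eqref{eq:atiyah}, the group $P''(V)$ is then spanned by tensors $\xi\otimes w$, where $\xi$ is a virtual representation of a finite dihedral quotient whose character vanishes at the identity and at all reflections. Such a $\xi$ is invariant under twisting by the sign of $V/C$, so it is induced from a virtual representation $\eta$ of $C$ of dimension zero. Choose a character $\theta$ of $C$ with $\theta^2=\det\eta$. Then $\eta'=\eta+\theta^{-1}-\theta$ also induces $\xi$. Having trivial determinant, $\eta'$ lies in the square of the augmentation ideal, so $\eta'\otimes w\in P''(C)$ by \eqref{eq:Zp}.

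Now consider all triples of an open subgroup $U$, a homomorphism $\chi\colon U\to\Z_p$, and a homogeneous class $w\in\widetilde L^*_\fin(\Z_p)$. Each gives a map of coefficient systems $O(\Gamma/U\times-)\to P''$, defined in the appropriate degree by $s\mapsto\tr(\chi^*w\cdot s)$. The sum of all these maps is surjective at every small subgroup. At finite subgroups the target is zero. At $C\cong\Z_p$ we use (ii) and take $U=CN$ and $\chi$ as in Lemma~\ref{lemma:character}; note that a non-zero map $C\to\Z_p$ induces a surjection on $\widetilde L^*_\fin$. At a dihedral $V$ we make the same choice with $U\cap V=C$ and use (iii).

By Proposition~\ref{prop:exact}, the group $\check P''(\Gamma)$ is thus generated by the elements $\tr_U^\Gamma(\chi^*w\cdot s)$ with $s\in\check O(U)$. By Lemma~\ref{lemma:dress}, some $p^as$ comes from $O(U)$. Use (i) to write $w=w'+p^aw''$ with $w'$ coming from $E$. Then $\tr(\chi^*w'\cdot s)$ comes from $\check P(\Gamma)$, and $\tr(\chi^*w''\cdot p^as)$ comes from $P''(\Gamma)$.
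\end{proof}
\end{prop}

\begin{proof}[Proof of Theorem~\ref{thm:extension}]
For an open subgroup of $\widehat\Pi$ of index prime to $p$, the transfer of $1$ is a unit of $MU^0_\fin(\widehat\Pi)$ by Lemma~\ref{lemma:split}. So it suffices to show that the restriction $o\in\pi_{-1}^\Gamma J(F)$ of $\partial y$ is zero.

The class $o$ vanishes on every small subgroup $V$. For finite $V$ this holds because $J(F)$ is reduced, and for dihedral $V$ it follows from Lemma~\ref{lemma:local}. Let $V\cong\Z_p$. In case (1), the image of $y$ in $F^0(S^1)$ is zero by naturality, since $(\tau_{\ge2}F)^0(S^1)=0$. In case (2), it lifts to $F^0_\fin(V)$ by \eqref{eq:Zp}.

In case (1), Theorem~\ref{thm:descent} now gives $o=0$. In case (2), the fiber $F'$ of $F\to F[v_1^{-1}]$ is of torsion type. Put $P'=\underline\pi_{-1}J(F')$ and $P_-=\underline\pi_{-1}J(F)$. By Proposition~\ref{prop:exact} and Theorem~\ref{thm:descent} we have a commutative diagram with exact rows
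\[
\begin{tikzcd}
P(\Gamma)\ar[r]\ar[d]&P''(\Gamma)\ar[r]\ar[d]&P'(\Gamma)\ar[r]\ar[d,"\cong"]&P_-(\Gamma)\ar[d]\\
\check P(\Gamma)\ar[r]&\check P''(\Gamma)\ar[r]&\check P'(\Gamma)\ar[r]&\check P_-(\Gamma).
\end{tikzcd}
\]
The assumption on $y$ says that $o$ dies in $J(F[v_1^{-1}])$, so it lifts to some $o'\in P'(\Gamma)$. Since $o$ also dies in $\check P_-(\Gamma)$, the image of $o'$ comes from $\check P''(\Gamma)$. By Proposition~\ref{prop:one}, $o'$ then comes from $P''(\Gamma)$, and so $o=0$.
\end{proof}

\begin{cor}\label{cor:good}
Let $\Pi$ be torsion-free, hyperbolic, and virtually compact special, and let $n\ge2$. The image of $K(n)^k_\fin(\widehat\Pi)\to K(n)^k(B\Pi)$ consists precisely of the classes that induce the trivial homomorphism $\Pi\to\pi_1\Sigma^kK(n)$.
\begin{proof}
After subtracting a constant, such a class lifts to $\tau_{\ge2}\Sigma^kK(n)$. So the theorem applies, with $G=1$ and $Q$ a finite model of $B\Pi$. Conversely, a loop in the classifying space of a finite group factors through that of a cyclic group. The reduced Morava $K$-theory of the latter is spanned by powers of an Euler class, and these vanish on $S^1$.
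\end{proof}
\end{cor}

\section{Modelling infinite loop spaces by locally finite groups}\label{sec:main}
We say that a space $X$ is \emph{modelled by a locally finite group} if there are a countable locally finite group $\Lambda$ and a map $B\Lambda\to X$ that induces an isomorphism on mod $p$ homology.

\begin{thm}\label{thm:main}
Let $E$ be an $MU$-module of bounded height with countable homotopy groups.
\begin{enumerate}
\item If $\pi_*E$ is $(p,v_1)$-power torsion, then $\Omega^\infty\tau_{\ge2}E$ is modelled by a locally finite group.
\item If $\pi_*E$ is torsion-free and even, then the base component of $\Omega^\infty E$ is modelled by a locally finite group.
\end{enumerate}
\end{thm}

The spectra $K(n)$ and $E(n)$ are $MU$-modules \cite[Chapter~V]{ekmm} of bounded height. So this contains Theorem~\ref{intro:Kn} as well as the case of $E(n)$ in Theorem~\ref{intro:MU}. We will build the group one homology class at a time.

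\subsection{The finite extension property}
\begin{defi}
A connected space $X$ has the \emph{finite extension property} if for every finite group $H$, every map $BH\to X$, and every $z\in H_*(X,BH)$ there are a finite group $H'\supset H$ and a factorization $BH\to BH'\to X$ such that $z$ dies in $H_*(X,BH')$.
\end{defi}

This property passes to homotopy retracts.

\begin{lemma}\label{lemma:union}
Let $X_1\to X_2\to\cdots$ be spaces with countable homology that have the finite extension property. Then their homotopy colimit $X$ is modelled by a locally finite group.
\begin{proof}
Starting with the trivial group, we choose finite groups $H_1\subset H_2\subset\cdots$ with compatible maps $BH_i\to X_i$, killing one relative class in each step. All the groups $H_*(X_i,BH_i)$ are countable, so a diagonal enumeration ensures that each of their elements is eventually killed. For $\Lambda=\bigcup H_i$ we get $H_*(X,B\Lambda)=0$.
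\end{proof}
\end{lemma}

\begin{prop}\label{prop:fep}
Let $X=\Omega^\infty\tau_{\ge2}F$ with $F$ of torsion type, or $X=\Omega^\infty F$ with $F$ of even type. Then $X$ has the finite extension property.
\end{prop}

For the proof we have to arrange the hypotheses of Theorem~\ref{thm:extension}. We begin with the one at height one. By a \emph{finite complex under $BH$} we mean a connected space obtained from $BH$ by attaching finitely many cells.

\begin{lemma}\label{lemma:brauer}
Let $K$ be a finite complex under $BH$, let $F_K$ be a sum of copies of $KU_\tor$, and let $y\in F_K^0(K)$. Then there are a map $K'\to K$ of finite complexes under $BH$ that is surjective on $H_*(-,BH)$, and a surjection from $\pi_1K'$ to a finite group $G$ that is injective on $H$, such that $y|_{K'}$ is pulled back from $BG$.
\begin{proof}
Let $B'$ be the image of $KU_\tor^0(K)$ in $B=\widetilde{KU}{}^0(BH)$. The quotient $B/B'$ embeds into the torsion group $KU_\tor^1(K,BH)$, so it is finite. Hence $B'$ has a $\Z_p$-basis consisting of classes of virtual representations. Lift this basis to $KU_\tor^0(K)$.

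The restriction of $y$ to $BH$ lies in $B'\otimes W$, in the notation of \eqref{eq:atiyah}, as can be checked one summand at a time. After subtracting a $W$-linear combination of our lifts, $y$ therefore comes from $F_K^0(K,BH)$, and then it involves only finitely many summands. Altogether
\[
y=\sum_{i=1}^rw_iy_i,
\]
where each $w_i\in W$ is viewed as a map $KU_\tor\to F_K$, and each $y_i\in KU_\tor^0(K)$ restricts to the class of a virtual representation of $H$. Every representation has a positive multiple whose reduced class lies in $B'$. So, writing each $y_i$ as a difference and adding a term with coefficient zero, we may assume that $y_i|_{BH}=\rho_i-\dim\rho_i$ for actual representations $\rho_i$, one of which is faithful.

Choose a prime $q$ not dividing $p|H|$. By Quillen \cite{quillen}, the Brauer lift identifies the $p$-primary factor of $B\GL(\overline\F_q)^+$ with $\Omega^\infty KU_\tor$. In particular, the homotopy fiber of $B\GL(\overline\F_q)\to\Omega^\infty KU_\tor$ is mod $p$ acyclic. Pull back the $r$-th power of this map along $(y_1,\dots,y_r)$ to obtain a homology equivalence $K''\to K$. Each $\rho_i$ is the Brauer lift of a representation over $\overline\F_q$ with the same kernel, so $BH$ lifts to $K''$. Let $K'\to K''$ be a finite complex under $BH$ that carries the finite group $H_*(K'',BH)$, and let $G$ be the image of $\pi_1K'$ in the locally finite group $\GL(\overline\F_q)^r$.
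\end{proof}
\end{lemma}

\subsection{Hyperbolization}
For each $d\ge2$, Charney and Davis \cite[Section~7]{charney-davis} construct a functor $\mathcal H$ on finite simplicial complexes of dimension at most $d$ and their embeddings, with the following properties. The polyhedron $\mathcal H(Z)$ is glued from pieces $\mathcal H(\sigma)$ in the same way as $Z$ is glued from its simplices $\sigma$. The piece of a vertex is a point, and the piece of a $d$-simplex is connected. The space $\mathcal H(Z)$ is locally $\mathrm{CAT}(-1)$, so its components are aspherical with hyperbolic fundamental groups. A map $\mathcal H(Z)\to Z$ that carries each $\mathcal H(\sigma)$ into $\sigma$ has degree one on all pieces, and is surjective on homology. By Lafont and Ruffoni \cite[Theorem~1.2]{lafont-ruffoni}, $\mathcal H$ can be chosen so that $\pi_1\mathcal H(Z)$ is virtually compact special for all $d$-dimensional $Z$.

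\begin{proof}[Proof of Proposition~\ref{prop:fep}]
Given $BH\to X$ and $z$, choose a finite complex $K$ under $BH$ with a map to $X$ such that $z$ comes from $H_*(K,BH)$. Let $y\in F^0(K)$ be the resulting class. By Lemmas~\ref{lemma:KU} and~\ref{lemma:brauer}, we may assume that $\pi_1K$ has a finite quotient $G\supset H$ from which the image of $y$ in $F[v_1^{-1}]^0(K)$ is pulled back. (If $F$ is of torsion type, this image is zero.)

The preimage of $BH$ in the associated $G$-cover of $K$ is $G\times_HEH$. Collapsing its components to points gives a connected $G$-complex $Z$, obtained from $G/H$ by attaching finitely many free cells, with $Z\hq G\simeq K$ under $BH$. Up to $G$-homotopy equivalence relative to $G/H$, we may assume that $Z$ is simplicial and that every simplex is a face of one of top dimension $d\ge2$. After subdividing, $Z/G$ is a simplicial complex whose simplices are the orbits of the simplices of $Z$.

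Now $Q=\mathcal H(Z)$ is connected, $G$ acts on it freely away from the orbit $G/H$, and $Q/G=\mathcal H(Z/G)$. So $Q$ satisfies the assumptions of Section~\ref{sec:descent}. By induction over the orbits of simplices, choose a $G$-map $Q\to Z$ that carries $\mathcal H(\sigma)$ into $\sigma$. It induces a map $B\Pi=Q\hq G\to K$ under $BH$. On $H_*(-,BH)$ this is the surjection $\widetilde H_*(Q/G)\to\widetilde H_*(Z/G)$, so $z$ dies in $H_*(X,B\Pi)$.

By Theorem~\ref{thm:extension}, the map $B\Pi\to\Omega^\infty F$ factors through $BH'$ for a finite quotient $H'$ of $\Pi$. We may assume that $H'$ surjects onto $G$, so that it contains $H$. If $F$ is of torsion type, the factorization lifts to the universal cover $X$, because $\Pi\to H'$ is surjective. In either case $z$ dies in $H_*(X,BH')$.
\end{proof}

For a simply connected $p$-local space $Y$, let $Y_\tor$ be the homotopy fiber of its rationalization. The map $Y_\tor\to Y$ is a mod $p$ homology equivalence.

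\begin{proof}[Proof of Theorem~\ref{thm:main}]
Part (1) follows from Proposition~\ref{prop:fep} and Lemma~\ref{lemma:union}. In (2), the base component $Y$ of $\Omega^\infty E$ is simply connected and $Y_\tor=\Omega^\infty E_\tor$, so the same results apply.
\end{proof}

\begin{warn}\label{warn:one}
Theorem~\ref{intro:Kn} fails for $n=1$ and odd $k$. In that case the space in question has spherical classes of odd degree that are non-zero in $K(1)$-homology, whereas $K(1)_*(B\Lambda)$ is even for every locally finite $\Lambda$ by \cite{atiyah}. Likewise, Theorem~\ref{intro:good} fails for $n=1$: consider the pullback of a generator of $\widetilde{K(1)}{}^3(S^3)$ to the hyperbolization of $S^3$.
\end{warn}

\subsection{Complex bordism}
The spectra $MU$ and $BP$ do not have bounded height, but their spaces can be assembled from spaces of spectra that do. The following completes the proof of Theorem~\ref{intro:MU}.

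\begin{cor}\label{cor:MU}
Let $E=\bigvee_j\Sigma^{2d_j}BP$, where only finitely many $d_j$ lie below any given bound; for example, $E=\Sigma^{2k}MU$. Then the base component $Y$ of $\Omega^\infty E$ is modelled by a locally finite group.
\begin{proof}
Put $r_n=1+p+\dots+p^n$. By Wilson's splitting theorem \cite{wilson}, see also \cite{boardman-wilson}, the map $\Omega^\infty\Sigma^iBP\to\Omega^\infty\Sigma^iBP\ser n$ has a section for $i\le2r_n$. Hence, for $i\le2r_{n-1}$, the principal fibration $\Omega^\infty\Sigma^iBP\ser n\to\Omega^\infty\Sigma^iBP\ser{n-1}$ is trivial, and the inclusion of its fiber, which is multiplication by $v_n$, has a retraction. Passing to the telescope, we see that $\Omega^\infty\Sigma^iBP\ser n$ is a retract of $\Omega^\infty\Sigma^iE(n)$ in this range.

Let $Y_n$ be the base component of $\Omega^\infty\bigvee_{d_j\le r_{n-1}}\Sigma^{2d_j}BP\ser n$. By the above and Proposition~\ref{prop:fep}, $(Y_n)_\tor$ has the finite extension property. The projections $Y_{n+1}\to Y_n$ have sections, and the connectivity of $Y\to Y_n$ tends to infinity. So the homotopy colimit of the $Y_n$ along these sections is equivalent to the homotopy limit along the projections, which is $Y$. Now apply Lemma~\ref{lemma:union} to the spaces $(Y_n)_\tor$.
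\end{proof}
\end{cor}

Finally, we return to symmetric monoidal categories.

\begin{cor}\label{cor:groupoid}
Let $X=\Omega^\infty e$ be one of the spaces in Theorem~\ref{thm:main} or Corollary~\ref{cor:MU}, with $e$ connective. Then there are a permutative groupoid $\mathcal C$ with finite automorphism groups and a map of spectra $\mathbf K(\mathcal C)^\wedge_p\to e^\wedge_p$ that has a section on infinite loop spaces.
\begin{proof}
Let $X$ be modelled by $\Lambda=\bigcup H_n$. Let $\mathcal C$ have objects $n\ge0$ with automorphism groups $H_n\wr\Sigma_n$, and equip it with the block sum. By the group completion theorem, its inclusion into the free permutative groupoid on $\Lambda$ induces an equivalence on $K$-theory. So $\mathbf K(\mathcal C)\simeq\Sigma^\infty_+B\Lambda$, which is $p$-adically equivalent to $\Sigma^\infty_+X$. The counit $\Sigma^\infty_+X\to e$ has a section on infinite loop spaces.
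\end{proof}
\end{cor}

\end{document}
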